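\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Hh}{H^{\frac12}}
\newcommand{\dHh}{\dot H^{\frac12}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Stretched exponential growth for the half-wave equation]{Stretched exponential growth of Sobolev norms for the cubic half-wave equation on the real line}
\author{Claude}
\date{Autonomous unpublished manuscript}
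\keywords{Half-wave equation, growth of Sobolev norms, multi-soliton, modulation theory, cubic Szeg\H{o} equation, Hankel operators}

\begin{abstract}
We prove that the cubic half-wave equation on the line, focusing or defocusing, has arbitrarily small smooth solutions whose $H^s$-norms, $s>\frac12$, exceed $\exp(t^a)$ for all large $t$, where $a>0$ is universal. The corresponding data are dense in $H^\infty$, below the ground state mass in the focusing case, and generic data reach this rate along a sequence of times. The rates previously known on the line were a power of $t$ at finite regularity and a power of $\log t$ for smooth data. In the focusing case, the growth is produced by a narrow Szeg\H{o} bubble which overtakes a long train of traveling waves and is compressed at every collision.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the long time behaviour of the cubic half-wave equation
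\begin{equation}\label{hw}
i\pa_tu=|D|u-\sigma|u|^2u,\qquad (t,x)\in\R\times\R,\qquad D=-i\pa_x,\qquad \sigma=\pm1 .
\end{equation}
For the focusing sign $\sigma=1$, G\'erard, Lenzmann, Pocovnicu and Rapha\"el \cite{GLPR} found a two-soliton whose $H^1$-norm grows for a while and then saturates. We show that one bubble can undergo such an interaction many times in a row, and that the gains multiply. This leads to smooth solutions whose Sobolev norms grow faster than any power of time.

\subsection{The cubic half-wave equation}

The flow preserves the mass, the momentum and the energy,
$$M(u)=\|u\|_{L^2}^2,\qquad P(u)=(Du,u),\qquad E(u)=\frac12(|D|u,u)-\frac\sigma4\int|u|^4,$$
and commutes with the scaling $u\mapsto\ell^{\frac12}u(\ell t,\ell x)$. Let $Q$ be the ground state of $|D|Q+Q=Q^3$, and let $H^\infty=\bigcap_mH^m$ with its Fr\'echet topology. For $\frac12<r\le\infty$, set
$$\mathcal X^r=\{u_0\in H^r(\R):\ \|u_0\|_{L^2}<\|Q\|_{L^2}\}\ \text{ if }\sigma=1,\qquad \mathcal X^r=H^r(\R)\ \text{ if }\sigma=-1 .$$
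Then \eqref{hw} defines a global continuous flow on $\mathcal X^r$, whose orbits are bounded in $\Hh$; see \cite{GG12,KLR}.

\subsection{Growth of high Sobolev norms}

The growth of the norms above the energy space measures the transfer of energy to high frequencies. For Schr\"odinger equations we refer to \cite{Bo,CKSTT,Ha,HPTV}. The resonant model of \eqref{hw} is the cubic Szeg\H{o} equation, which has a Lax pair built on Hankel operators \cite{GG10}. Its generic smooth solutions on the circle have superpolynomial excursions \cite{GG17}. On the line it has a two-soliton growing like $t^{2s-1}$ in $H^s$ \cite{Po11}, and unbounded orbits are generic \cite{GP}. Approximation by the Szeg\H{o} flow gives large growth in finite time for the half-wave equation \cite{GG12,Po13}.

The solution of \cite{GLPR} has mass of order $\eta\ll1$. Its $H^1$-norm grows linearly up to a time of order $\eta^{-1}$ and keeps the same size afterwards. That paper asks whether unbounded orbits exist, whether they are generic, and which rates are possible below the bound $e^{O(t^2)}$ coming from \cite{Th}. The first two questions were recently answered by Chen, with the best rates on the line that we know of.

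\begin{theorem}[\cite{Ch1}]\label{old}
{\rm (i)} Let $\sigma=1$, $\frac12<s\le1$ and $0\le k<\frac{2s(2s-1)}{4s-1}$. For a dense set of data in $\mathcal X^s$, $t^{-k}\|u(t)\|_{H^s}\to\infty$ as $t\to+\infty$.

{\rm (ii)} Let $\sigma=\pm1$. For a dense $G_\delta$ set of data in $\mathcal X^\infty$, all $s>\frac12$ and all $0\le k<\frac{2s-1}{4s-1}$, $\limsup_{t\to+\infty}(\log t)^{-k}\|u(t)\|_{H^s}=\infty$.
\end{theorem}

On the circle, Chen \cite{Ch2} also constructed solutions of the defocusing equation which belong to $H^s$ for $s<\frac32$ and grow exponentially. They are modeled on solutions found by Xu \cite{Xu} for a perturbed Szeg\H{o} equation, and they are driven by a plane wave, which would have infinite mass on the line.

\subsection{Statement of the result}

\begin{theorem}[Stretched exponential growth]\label{main}
There exists a universal constant $a>0$ such that the following holds for $\sigma=\pm1$.

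\noindent{\it 1. Growth at all large times.} For a dense set of data in $\mathcal X^\infty$,
\begin{equation}\label{growth}
\lim_{t\to+\infty}e^{-t^a}\|u(t)\|_{H^s}=+\infty\qquad\text{for every }s>\tfrac12 .
\end{equation}

\noindent{\it 2. Genericity.} Let $\frac12<r\le\infty$. For a dense $G_\delta$ set of data in $\mathcal X^r$,
$$\limsup_{t\to+\infty}e^{-t^a}\|u(t)\|_{H^s}=+\infty\qquad\text{for every real }s\in(\tfrac12,r].$$
\end{theorem}

Theorem \ref{main} follows from a finite time statement: small smooth data reach exponentially large frequencies in polynomial time. We write $\Pi_{>N}$ for the projection onto the frequencies $\xi>N$.

\begin{theorem}[Exponential transfer in polynomial time]\label{packet}
Let $\sigma=\pm1$. There exist constants $A,c,C_m>0$ such that, for every large integer $n$, \eqref{hw} has a solution $u_n$ with
$$\|u_n(0)\|_{H^m}\le C_mn^{-\frac12}\ \ \text{for all }m\in\mathbb N,\qquad
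\|\Pi_{>e^{cn}}u_n(t)\|_{\dHh}\ge n^{-A}\ \ \text{for }\Big(\frac n2\Big)^A\le t\le n^A .$$
\end{theorem}

\subsection{Comments on the result}

\noindent1. {\it The mechanism.} In the focusing case, $u_n$ is a rescaled sum of $n$ traveling waves and one much narrower bubble, which overtakes them one after the other. The law of concentration during a collision is the one found in \cite{GLPR}. We rewrite it as a linear scattering problem and prove that its reflection coefficient is not small. The proof rests on the $x^{-2}$ tail of the traveling waves, which is also the cause of the saturation in \cite{GLPR}.

\smallskip\noindent2. {\it The remainder.} To obtain smooth data we integrate forwards in time, and we control the remainder in $\Hh$ only. Uniformity in the width of the bubble comes from the largest singular value of a high frequency Hankel operator, which we show to be almost conserved by the half-wave flow.

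\smallskip\noindent3. {\it Ideas taken from earlier work.} The description of the traveling waves is quoted from \cite{GLPR}. The cancellation in Lemma \ref{hankel} is the Lax pair identity of \cite{GG10}, with an extra term due to negative frequencies. The stability of the train follows the method of localized conservation laws of \cite{MMT}; see \cite{Li} for two half-wave solitons. Parameters are selected by a topological argument, as in \cite{CMM}. A squared Blaschke factor is also used to describe the remainder in \cite{Ch2}, and our defocusing construction is a finite mass version of the resonance in \cite{Xu,Ch2}. The passage from Theorem \ref{packet} to Theorem \ref{main} is the gluing argument of \cite{Ch1}, which follows the scheme of \cite{Ha}.

\smallskip\noindent4. {\it What remains open.} The exponent $a$ given by the proof is small, and we do not claim that it is optimal. Our data have no prescribed spatial decay. We do not decide whether generic solutions also have backward cascades.

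\subsection{Strategy of the proof}

\noindent{\bf Step 1:} {\it The collision matrix} (Section \ref{secQ}). We attach to a traveling wave a linear area preserving map of the plane, and we show that it has a contracting direction.

\smallskip\noindent{\bf Step 2:} {\it A bubble on a background} (Section \ref{secB}). We derive the modulation equations of a narrow bubble on a general background. We also reduce the control of the remainder to the control of its low frequencies.

\smallskip\noindent{\bf Step 3:} {\it The train} (Section \ref{secT}). We prove that $n$ distant traveling waves persist until the last collision. We then choose their $n$ phases so that the bubble enters every collision in the contracting direction.

\smallskip\noindent{\bf Step 4:} {\it Conclusion} (Sections \ref{secD} and \ref{secP}). In the defocusing case the train is replaced by a long wave of small amplitude. Rescaling and gluing give the two theorems.

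\medskip\noindent{\bf Notations.} We set $\la f,g\ra=\int f\bar g$, $(f,g)=\Re\la f,g\ra$, $\la y\ra=\sqrt{1+y^2}$ and $\|f\|_{H^s}=\|(1+|D|)^sf\|_{L^2}$. The projections onto positive and negative frequencies are $f^\pm=\Pi^\pm f$, with ranges $L^2_\pm$. Elements of $L^2_+$ are identified with their holomorphic extensions to the upper half-plane. The projections $\Pi_{\le N}=1-\Pi_{>N}$ and $\Pi_{<N}$ are also one-sided. A dot is a time derivative, and constants in $\lesssim$ are absolute. We use freely the standard bounds
\begin{equation}\label{standard}
\|f\|_{L^r}\lesssim\sqrt r\,\|f\|_{\Hh}\ \ (2\le r<\infty),\qquad \||f|^2f\|_{H^{\frac14}}\lesssim\|f\|^3_{\Hh},\qquad \|[|D|,\chi]\|_{L^2\to L^2}\lesssim\|\chi'\|_{L^\infty}.
\end{equation}

\section{Properties of the traveling waves}\label{secQ}

\subsection{Algebra for the Szeg\H{o} profile}

For $p=z+i\ka$ with $z\in\R$ and $\ka>0$, let
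$$q=q_p=\frac{2\ka}{y-\bar p},\qquad \Theta=\frac{y-p}{y-\bar p}.$$
Then $|\hat q(\xi)|=4\pi\ka e^{-\ka\xi}\mathbf 1_{\xi>0}$, and the Szeg\H{o} soliton is $Q^+=q_{i/2}$. From $|q|^2=i(q-\bar q)$ we get
\begin{equation}\label{alg}
\Pi^+\bar q=0,\qquad \Pi^+|q|^2=iq,\qquad \Pi^+(|q|^2q)=q+iq^2 .
\end{equation}
For $g\in L^2_+$, the conditions $\la g,q\ra=\la g,q^2\ra=0$ mean that $g(p)=g'(p)=0$, that is, $g=\Theta^2f$ with $f\in L^2_+$. In this case $\bar q^2g\in L^2_+$. Since $\bar\Theta D\Theta=2\ka|y-p|^{-2}$, we then have
\begin{equation}\label{blaschke}
q^2\bar g\in L^2_-,\qquad \|g\|^2_{\dHh}=\|f\|^2_{\dHh}+\int\frac{4\ka|f|^2}{|y-p|^2}\,dy .
\end{equation}

\subsection{The profile $Q_\beta$}

Throughout, $\eta=1-\beta>0$ is small.

\begin{proposition}[{\cite[Propositions 2.3, 2.6, 3.7 and 3.9]{GLPR}}]\label{Qbeta}
There are solutions $Q_\beta$ of $\eta^{-1}(|D|-\beta D)Q_\beta+Q_\beta=|Q_\beta|^2Q_\beta$ such that, as $\eta\to0$, $Q_\beta\to Q^+$ in every $H^m$ and
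\begin{gather}
|Q_\beta(y)|+|yQ_\beta'(y)|\lesssim\frac1{\la y\ra(1+\eta|y|)},\label{decay}\\
\eta y^2Q_\beta(y)=-2i+o(1)+O\Big(\frac1{\eta y}\Big)\quad\text{uniformly for }y\ge\eta^{-1}.\label{tail}
\end{gather}
\end{proposition}

The expansion in \cite{GLPR} reads $Q_\beta(y)=\frac{c_\beta}yF(-\frac{\eta y}{1+\beta})+O(y^{-2})$, with $c_\beta\to1$ and $F(x)=\int_0^\infty\frac{se^{-s}}{s-ix}ds$. It gives \eqref{tail} because $F(x)=\frac ix+O(x^{-2})$.

The next lemma is a variant of the coercivity estimates of \cite{Po12,GLPR}.

\begin{lemma}[Coercivity]\label{coer}
Let $\mathcal L_\beta g=\eta^{-1}(|D|-\beta D)g+g-2|Q_\beta|^2g-Q_\beta^2\bar g$. There are $c,C>0$ such that, for small $\eta$ and all $g\in\Hh$,
$$(\mathcal L_\beta g,g)\ge c\|g\|^2_{\Hh}-C|\la g,Q_\beta\ra|^2-C|\la g,Q_\beta'\ra|^2 .$$
\end{lemma}

\begin{proof}
Let $\mathcal Lg=Dg+g-2|Q^+|^2g-(Q^+)^2\bar g$. If $g\in L^2_+$ and $\la g,Q^+\ra=\la g,(Q^+)'\ra=0$, then \eqref{blaschke} with $p=\frac i2$ gives $(\mathcal Lg,g)=\|f\|^2_{\Hh}\gtrsim\|g\|^2_{\Hh}$. Splitting off a finite dimensional component, we obtain the desired inequality on $\Hh\cap L^2_+$, with $\mathcal L,Q^+$ in place of $\mathcal L_\beta,Q_\beta$.

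For general $g$, put $\|g\|_*^2=\|g\|^2_{\Hh}+\eta^{-1}\|g^-\|^2_{\dHh}$. The Gagliardo--Nirenberg inequality gives $\|Q_\beta^2g^-\|_{L^2}\lesssim\|g^-\|_{L^4}\lesssim\eta^{\frac14}\|g\|_*$. Since $Q_\beta\to Q^+$ in $H^1$,
$$(\mathcal L_\beta g,g)=(\mathcal Lg^+,g^+)+\frac{1+\beta}\eta\|g^-\|^2_{\dHh}+\|g^-\|^2_{L^2}+o(1)\|g\|_*^2 .$$
Finally, $\la g,Q_\beta\ra$ and $\la g,Q_\beta'\ra$ differ from $\la g^+,Q^+\ra$ and $\la g^+,(Q^+)'\ra$ by $o(1)\|g\|_{L^2}$.
\end{proof}

\subsection{The collision matrix}

A collision between $Q_\beta$ and a bubble of amplitude $\lambda$ will be described by the real-linear equation
\begin{equation}\label{ode}
\dot\zeta=i|Q_\beta(t)|^2\zeta-\lambda e^{i(1-\lambda^2)t}Q_\beta(t)\bar\zeta,\qquad \zeta(t)\in\mathbb C .
\end{equation}
By \eqref{decay}, $\int|Q_\beta|\lesssim|\log\eta|$. Hence the map $\Sigma_\lambda:\zeta(-\infty)\mapsto\zeta(+\infty)$ is well defined, and for $0<\lambda\le2$ all the propagators of \eqref{ode} have norm at most $\eta^{-C}$.

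\begin{proposition}[Existence of a contracting direction]\label{reflect}
There is $\nu_0>0$ such that, for all small $\eta$, there exist $\lambda\in[\frac34,\frac54]$ and $\vartheta\in\R$ with
$$|\Sigma_\lambda e^{i\vartheta}|=e^{-\nu},\qquad \nu_0\le\nu\lesssim|\log\eta| .$$
\end{proposition}

\begin{proof}
Write $\lambda=\sqrt{1+\delta}$ with $|\delta|\le\frac14$. The vector $(\zeta,\bar\zeta)$ solves the linear system with matrix
$$\begin{pmatrix}i|Q_\beta|^2&-\lambda e^{-i\delta t}Q_\beta\\-\lambda e^{i\delta t}\overline{Q_\beta}&-i|Q_\beta|^2\end{pmatrix}.$$
For real $\delta$, its propagators have the form $\left(\begin{smallmatrix}\mathsf a&\mathsf b\\ \bar{\mathsf b}&\bar{\mathsf a}\end{smallmatrix}\right)$ with $|\mathsf a|^2-|\mathsf b|^2=1$. Let $\mathsf a,\mathsf b$ be the entries of the propagator $\mathsf T$ from $-\infty$ to $+\infty$. The smaller singular value of $\Sigma_\lambda$ is $|\mathsf a|-|\mathsf b|$. It is therefore enough to find a large absolute constant $m$ such that, for small $\eta$, the assumption
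\begin{equation}\label{absurd}
|\mathsf b(\delta)|\le m^{-2}\qquad\text{for all }\delta\in[-\tfrac14,\tfrac14]
\end{equation}
leads to a contradiction.

\smallskip\noindent{\bf Step 1:} Separation of the tails. Let $\ell=m/\eta$, and factor $\mathsf T=\mathsf T_+\mathsf T_0\mathsf T_-$ at the times $\pm\ell$. Let $\mathsf a_0,\mathsf b_0$ be the first row of $\mathsf T_0$. By \eqref{decay}, $\int_{|t|>\ell}|Q_\beta|\lesssim m^{-1}$ and $\int_{|t|>\ell}|Q_\beta|^2\lesssim m^{-2}$. Hence
$$\mathsf T_\pm=\begin{pmatrix}1&\mathsf b_\pm\\ \bar{\mathsf b}_\pm&1\end{pmatrix}+O(m^{-2}),\qquad \mathsf b_\pm=-\lambda\int_{\pm t>\ell}e^{-i\delta t}Q_\beta(t)\,dt=O(m^{-1}).$$
From \eqref{absurd} and $\mathsf T_0=\mathsf T_+^{-1}\mathsf T\mathsf T_-^{-1}$ we get $\mathsf b_0=O(m^{-1})$, and so $|\mathsf a_0|^2=1+O(m^{-2})$. Multiplying out gives $\mathsf b=\mathsf b_0+\mathsf a_0\mathsf b_-+\bar{\mathsf a}_0\mathsf b_++O(m^{-2})$. We multiply by $\mathsf a_0$ and obtain
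\begin{equation}\label{born}
\mathsf b_+=F+O(m^{-2})\ \text{ on }[-\tfrac14,\tfrac14],\qquad F:=-\mathsf a_0\mathsf b_0-\mathsf a_0^2\mathsf b_- .
\end{equation}

\smallskip\noindent{\bf Step 2:} Analytic continuation. The matrix $\mathsf T_0$ is holomorphic in $\delta$ near the disc $|\delta|\le\frac14$. Conjugating the system by $\operatorname{diag}(e^{i\delta t/2},e^{-i\delta t/2})$ and using Gronwall's lemma, we find $\|\mathsf T_0\|\le\eta^{-C}e^{2\ell|\Im\delta|}$. The function $\mathsf b_-$ is holomorphic in the upper half-disc, and it is continuous and bounded on its closure. So $F$ is holomorphic there, with $|F|\lesssim\eta^{-2C}e^{4\ell\Im\delta}$.

Fix a nonzero $\chi\in C_c^\infty(4,5)$ with $\chi\ge0$, and let $\varphi(\delta)=\int\chi(t/\ell)e^{i\delta t}dt$. For $\Im\delta\ge0$ and every $N$,
$$|\varphi(\delta)|\le C_N\,\ell\,(1+\ell|\delta|)^{-N}e^{-4\ell\Im\delta}.$$
We integrate \eqref{born} against $\varphi/\lambda$ over $[-\frac14,\frac14]$. For the term $F$ we move the contour to the upper half-circle and take $N$ large, which gives $O(\eta)$. For the term $\mathsf b_+/\lambda$ we extend the integral to $\R$, at the cost $O(\eta)$, and use Fourier inversion. Since $\|\varphi\|_{L^1(\R)}\lesssim1$, the result is
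$$\Big|\int\chi(t/\ell)Q_\beta(t)\,dt\Big|\lesssim m^{-2}+\eta .$$
By \eqref{tail}, the left-hand side is $\gtrsim(\eta\ell)^{-1}=m^{-1}$. This is a contradiction for $m$ large and $\eta$ small.
\end{proof}

\section{A narrow bubble on a background}\label{secB}

\subsection{Admissible decompositions}

From now on $n$ is a large integer, and
$$R=n^L,\qquad K=R^{20},$$
where $L$ is a large absolute integer. We write $f\preceq g$, or $f=O^*(g)$, if $|f|\le n^Cg$ for all $n\ge n_0(L)$, with an absolute constant $C$ which is {\it independent of $L$}. Finitely many such constants occur. We choose $L$ so that $n^CR^{-\frac18}\to0$ for all of them.

We work in the variable $y=x-t$, in which \eqref{hw} becomes
\begin{equation}\label{eq}
\pa_tu=2\pa_yu^-+i\sigma|u|^2u .
\end{equation}
Besides $M$ and $P$ we use the conserved quantity
$$J(u)=E(u)-\frac12P(u)=(|D|u^-,u^-)-\frac\sigma4\int|u|^4 .$$

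\begin{definition}\label{adm}
Let $u$ be an $H^\infty$ solution of \eqref{eq} on $[0,\tau]$, with $\tau\le2n^3R$. Consider a decomposition
$$u=W+B+\e,\qquad B=\alpha q_p,\qquad p=z+i\ka,$$
where $W\in C^1([0,\tau],H^1)$ and $\alpha,p$ are complex valued $C^1$ functions. It is admissible if $\e(0)=0$ and, on $[0,\tau]$,
\begin{gather}
\e^+(p)=(\e^+)'(p)=0,\label{ortho}\\
\|W\|_{H^1}\le n^3,\quad\|\e\|_{\Hh}\le R^{-\frac12},\quad\tfrac12\le|\alpha|\le2,\quad|z|\le R^{-4},\quad e^{-n^2}\le\ka\le R^{-200}.\label{boot}
\end{gather}
\end{definition}

In this section we fix an admissible decomposition. Note that $\|u\|_{\Hh}\preceq1$. We set
$$w(t)=W(t,0),\qquad\Psi=2\pa_yW^-+i\sigma|W|^2W-\pa_tW,$$
so that
\begin{equation}\label{eqe}
\pa_t\e-2\pa_y\e^-+\pa_tB=G:=\Psi+i\sigma(|u|^2u-|W|^2W).
\end{equation}
We use the two averages
$$[f]_p=\int\frac{|f(y)|}{|y-p|}\,dy,\qquad\mathcal P_pf=\int\frac{\ka|f(y)|}{|y-p|^2}\,dy\le[f]_p .$$
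H\"older's inequality gives $[f]_p\lesssim r\ka^{-\frac1r}\|f\|_{L^r}$ for $r\ge2$, and we take $r=n^2$. Together with Cauchy's formula and \eqref{standard}, this yields
\begin{equation}\label{log}
|f^+(p)|+\ka|(f^+)'(p)|+\ka^2|(f^+)''(p)|\lesssim[f]_p,\qquad[f^k]_p\preceq\|f\|^k_{\Hh}\quad(k=1,2,3).
\end{equation}

\subsection{Modulation equations}

\begin{lemma}[Modulation equations]\label{mod}
Let $\rho=\|\e\|_{\Hh}$ and $\Mod=|e_1|+|e_2|$, where
$$e_1=\frac{\dot\alpha}\alpha-i\sigma\big(|\alpha|^2+2|w|^2+2\Im(\alpha\bar w)\big),\qquad e_2=\frac{\dot z-i\dot\ka}{2\ka}+\sigma|\alpha|^2-i\sigma\alpha\bar w .$$
Then
\begin{equation}\label{fine}
\Mod\preceq[\Psi]_p+R^{-2}+\rho^2+\rho|w|+[W\e]_p+\mathcal P_p\e^- .
\end{equation}
In particular, by \eqref{log},
\begin{equation}\label{rough}
\Mod\preceq[\Psi]_p+R^{-2}+\rho .
\end{equation}
\end{lemma}

\begin{proof}
We differentiate \eqref{ortho} in time and use \eqref{eqe}:
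\begin{equation}\label{system}
(\pa_tB)(p)=G^+(p),\qquad(\pa_tB)'(p)=(G^+)'(p)+\dot p\,(\e^+)''(p).
\end{equation}
Let $G_0=i\sigma(|w+B|^2(w+B)-|w|^2w)$. By \eqref{alg},
\begin{align*}
G_0^+&=i\sigma\alpha\big[(|\alpha|^2+2|w|^2+2i\bar\alpha w)q+(i|\alpha|^2+\alpha\bar w)q^2\big],\\
\pa_tB&=\alpha\Big[\Big(\frac{\dot\alpha}\alpha+\frac{\dot\ka}\ka\Big)q+\frac{\dot z-i\dot\ka}{2\ka}q^2\Big].
\end{align*}
Thus $\pa_tB-G_0^+=\alpha[(e_1-2\Im e_2)q+e_2q^2]$. The pair $(f(p),\ka f'(p))$ equals $(-i,\frac12)$ for $f=q$ and $(-1,-i)$ for $f=q^2$. These two vectors are independent, so
\begin{equation}\label{invert}
\Mod\lesssim|(\pa_tB-G_0^+)(p)|+\ka|(\pa_tB-G_0^+)'(p)| .
\end{equation}

Next write $G=G_0+i\sigma(2|B|^2\e^++B^2\overline{\e^+})+G_1$. Since $|W|\preceq1$ and $|W-w|\preceq|y|^{\frac12}$,
$$|G_1|\preceq|\Psi|+|y|^{\frac12}|B|+|B\e^-|+|W\e|+|\e|^2+|\e|^3 .$$
We have $[|y|^{\frac12}B]_p\lesssim\ka^{\frac12}+|z|^{\frac12}\lesssim R^{-2}$ and $[B\e^-]_p\lesssim\mathcal P_p\e^-$. Hence $[G_1]_p$ is controlled by the right-hand side of \eqref{fine}.

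By \eqref{ortho} and \eqref{blaschke}, $B^2\overline{\e^+}\in L^2_-$. The function $|B|^2\e^+$ belongs to $L^2_+$ and vanishes at $p$, where its derivative is $-i\ka|\alpha|^2(\e^+)''(p)$. So \eqref{system} and \eqref{invert} give
$$\Mod\lesssim[G_1]_p+\ka^2|(\e^+)''(p)|\,\Big|\frac{\dot p}\ka+2\sigma|\alpha|^2\Big| .$$
The last term is $O^*(\rho(|w|+\Mod))$, and we absorb the part containing $\Mod$.
\end{proof}

The proof shows that, under \eqref{boot}, the linear system \eqref{system} for $(\dot\alpha,\dot p)$ is invertible. Given $W$, the implicit function theorem therefore continues $(\alpha,p)$, subject to \eqref{ortho}, beyond any time at which \eqref{boot} holds.

The modulation equations become linear in the unknown $\psi=\sqrt\ka\,e^{\frac i2\arg\alpha}$, where the argument is continuous in time. Indeed, $\dot\ka/\ka=-2\sigma\Re(\alpha\bar w)+O(\Mod)$, and
\begin{equation}\label{psi}
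\dot\psi=\sigma\Big(\frac i2(|\alpha|^2+2|w|^2)\psi-|\alpha|w\bar\psi\Big)+O(\Mod)|\psi| .
\end{equation}

\subsection{An almost conserved singular value}

The Hankel operator $H_fh=\Pi^+(f\bar h)$ on $L^2_+$ is antilinear, and symmetric for the real scalar product. In Fourier variables its kernel is $\frac1{2\pi}\hat f(\xi+\xi')$, $\xi,\xi'>0$. Computing the $L^2$-norm of this kernel, without and with the weight $(\xi/\xi')^\theta$, gives
\begin{equation}\label{HS}
2\pi\|H_f\|^2_{HS}=\|f^+\|^2_{\dHh},\qquad\|H_fh\|_{\dot H^\theta}\lesssim\|f\|_{\dHh}\|h\|_{\dot H^\theta}\quad(|\theta|\le\tfrac14).
\end{equation}
The operator $H_Bh=\alpha\overline{h(p)}q$ has kernel $\Theta L^2_+$. As a real-linear operator, its nonzero eigenvalues are $\pm|\alpha|$, and they are simple. Let
$$U=\Pi_{>K}u,\qquad v=u-U-W,\qquad\mu=\|H_U\|_{L^2\to L^2}.$$
Since $\Pi_{>K}W$ and $\Pi_{\le K}B$ are $O^*(R^{-10})$ in $\Hh$, we have
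\begin{equation}\label{Uv}
U-B=\Pi_{>K}\e+O^*(R^{-10}),\quad v=\Pi_{\le K}\e+O^*(R^{-10})\ \text{ in }\Hh,\qquad\|U\|_{L^2}\preceq R^{-10}.
\end{equation}

\begin{lemma}\label{hankel}
On $[0,\tau]$, $|\mu(t)-\mu(0)|\preceq R^{-2}$.
\end{lemma}

\begin{proof}
{\bf Step 1:} The eigenfunction. By \eqref{HS} and \eqref{Uv}, $\|H_U-H_B\|\lesssim R^{-\frac12}$. So $\mu$ is a simple eigenvalue of $H_U$, at distance at least $\frac14$ from the rest of the spectrum. We choose a unit eigenfunction $h$ which is $C^1$ in time. Then
$$\dot\mu=\Re\int\pa_tU\,\bar h^2,\qquad\|\pa_th\|_{L^2}\lesssim\|\pa_tU\,\bar h\|_{L^2},\qquad\pa_tU=i\sigma\Pi_{>K}(|u|^2u).$$
We have $(\mu-H_{U-B})h=H_Bh$, and the right-hand side is a bounded multiple of $q/\|q\|_{L^2}$. By \eqref{HS}, the Neumann series for $h$ converges in $L^2$ and in $\dot H^{\pm\frac14}$. Thus
\begin{equation}\label{hloc}
\|h\|_{\dot H^{\frac14}}\lesssim\ka^{-\frac14},\qquad\|h\|_{\dot H^{-\frac14}}\lesssim\ka^{\frac14}.
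\end{equation}
Let $r=n^2$. H\"older's inequality and the embedding $\dot H^{\frac14}\subset L^4$ give
$$\|fh\|_{L^2}\le\|f\|_{L^r}\|h\|_{L^4}^{4/r}\lesssim\ka^{-\frac1r}\|f\|_{L^r}\lesssim\|f\|_{L^r}.$$
The norm of $\Pi_{>K}$ on $L^r$ is $O(r)$ by the theorem of M.~Riesz. Hence, by \eqref{standard},
\begin{equation}\label{hdot}
\|\pa_th\|_{L^2}+\|(1+|u|^2)h\|_{L^2}\preceq1 .
\end{equation}

\smallskip\noindent{\bf Step 2:} The Lax cancellation. By \eqref{hloc}, $\|\Pi_{\le K}h\|_{L^2}\lesssim(K\ka)^{\frac14}\le R^{-45}$. Every $f\in L^2_+$ satisfies
\begin{equation}\label{square}
\|\Pi_{\le K}(f^2)\|_{L^2}\lesssim K^{\frac12}\|\Pi_{\le K}f\|^2_{L^2}.
\end{equation}
It follows that $\dot\mu=-\sigma\Im\int|u|^2u\bar h^2+O^*(R^{-20})$.

Write $u\bar h=f+\bar g$ with $f,g\in L^2_+$. Then $f=\mu h+k$, where $k=H_{u-U}\Pi_{\le K}h$. The function $k$ has frequencies in $[0,K]$, so Bernstein's inequality gives $\|k\|_{L^2}+\|k\|_{L^\infty}\preceq KR^{-45}\le R^{-20}$. The identity $(f+\bar g)^2=2f(f+\bar g)-f^2+\bar g^2$ yields
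\begin{align*}
\int|u|^2u\bar h^2&=2\int|u|^2f\bar h-\int\bar uf^2+\overline{\int ug^2}\\
&=2\mu\int|uh|^2-\mu^3+\overline{\int u^-g^2}+O^*(R^{-20}).
\end{align*}
Here we used $\int u\bar h^2=\la f,h\ra$ and $\int u^+g^2=0$. The first two terms are real, so
$$|\dot\mu|\le\Big|\int u^-g^2\Big|+O^*(R^{-20}).$$

\smallskip\noindent{\bf Step 3:} The negative frequencies. Let $u_\flat=\Pi_{<-K}u$. Since $g=\Pi^+(\bar uh)$, for $0\le\xi\le K$ we have
$$|\hat g(\xi)|\lesssim K^{\frac14}\|u\|_{H^{\frac14}}\|h\|_{\dot H^{-\frac14}}\preceq R^{-45}.$$
By \eqref{square}, $\int(u^--u_\flat)g^2=O^*(R^{-20})$.

The remaining part $u_\flat$ moves at speed $-2$. Indeed, $(\pa_t-2\pa_y)u_\flat=i\sigma\Pi_{<-K}(|u|^2u)$. By \eqref{standard}, this source and $u_\flat(0)$ are $O^*(K^{-\frac14})$ in $L^2$. Recall that $\tau\preceq R$. Duhamel's formula and \eqref{hdot} give
$$\sup_y\|u_\flat(\cdot,y)\|_{L^2(0,\tau)}\preceq RK^{-\frac14}=R^{-4},\qquad\Big\|\sup_{t\le\tau}|h|\Big\|_{L^2_y}\le1+\int_0^\tau\|\pa_th\|_{L^2}\,dt\preceq R .$$
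So $\|u_\flat h\|_{L^2_{t,y}}\preceq R^{-3}$. Finally $|g|\le(|u|+\mu)|h|+|k|$, and \eqref{hdot} gives
$$\int_0^\tau\!\!\int|u_\flat||g|^2\,dy\,dt\preceq\tau^{\frac12}\|u_\flat h\|_{L^2_{t,y}}+R^{-19}\preceq R^{-\frac52}.\qedhere$$
\end{proof}

\subsection{Reduction to low frequencies}

\begin{proposition}\label{reduce}
Let $X=\|U\|^2_{\dHh}-2\pi\mu^2$. Then $X\ge0$ and, up to errors $O^*(R^{-2})$ on $[0,\tau]$,
\begin{equation}\label{cons}
M(W+v)=M(W(0)),\qquad J(W+v)=J(W(0)),\qquad P(W+v)+X=P(W(0)).
\end{equation}
Moreover,
\begin{equation}\label{control}
\|\e\|^2_{\Hh}\preceq X+\|v\|^2_{\Hh}+R^{-2},\qquad\big||\alpha|-|\alpha(0)|\big|\preceq\|\e\|_{\Hh}+R^{-2}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{HS}, $X=2\pi(\|H_U\|^2_{HS}-\mu^2)\ge0$. Since $\e(0)=0$, \eqref{Uv} shows that $X(0)$ and $\|v(0)\|_{\Hh}$ are $O^*(R^{-10})$. Removing $U$ from $u$ changes $M$ and $J$ by $O^*(\|U\|_{L^2})$, while $P(u)=P(W+v)+X+2\pi\mu^2$. So \eqref{cons} follows from the conservation laws and Lemma \ref{hankel}. The same lemma gives the bound on $|\alpha|$, because $|\mu-|\alpha||\lesssim\|U-B\|_{\dHh}$.

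Let $\Pi_\Theta$ be the orthogonal projection onto $\Theta L^2_+$, so that $\Pi_\Theta H_B=0$. By \eqref{ortho}, $\e^+=\Theta^2f$ with $f\in L^2_+$, and multiplication by $\Theta$ conjugates $H_f$ to the compression of $H_{\e^+}$ to $\Theta L^2_+$. Since $\e^+=U-B+v^+$, \eqref{HS} gives
$$\|f\|_{\dHh}\lesssim\|\Pi_\Theta H_U\Pi_\Theta\|_{HS}+\|v\|_{\Hh}.$$
The operator $H_U$ differs from $g\mapsto\mu\la h,g\ra h$ by an operator of Hilbert--Schmidt norm $\sqrt{X/2\pi}$. Also $\mu\Pi_\Theta h=\Pi_\Theta H_{U-B}h=O(R^{-\frac12})$ in $L^2$. Hence
$$\|\Pi_\Theta H_U\Pi_\Theta\|_{HS}\lesssim\sqrt X+\|\Pi_\Theta h\|_{L^2}^2\lesssim\sqrt X+R^{-1}.$$
Finally $\|f\|_{L^2}+\|\e^-\|_{\Hh}\preceq\|v\|_{\Hh}+R^{-10}$, and $\|\e^+\|_{\Hh}\preceq\|f\|_{\Hh}$ by \eqref{blaschke} and \eqref{log}.
\end{proof}

\section{The train of traveling waves}\label{secT}

In this section $\sigma=1$ and $\eta=n^{-2}$, and $\lambda,\vartheta,\nu$ are given by Proposition \ref{reflect}.

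\subsection{Parametrization of the flow}

Let $V(y)=Q_\beta(y/\eta)$. By Proposition \ref{Qbeta},
\begin{equation}\label{V}
2|D|V^-+\eta DV+V=|V|^2V,\qquad|V|+|V'|+\big||D|V^-\big|\preceq\la y\ra^{-2},\qquad\|V\|_{H^2}\preceq1,
\end{equation}
where the bound on $|D|V^-$ comes from the equation. Thus $e^{it}V(y+\eta t)$ solves \eqref{eq}. For $\theta\in\R^n$, let $u$ be the solution with data
$$u(0,y)=\sum_{j=1}^ne^{i\theta_j}V(y-jR)+\lambda q_{i\ka_0}(y),\qquad\ka_0=R^{-202}.$$
Its mass is $O(n^{-1})$, so it is global. The $j$-th collision will take place between $t_j$ and $t_{j+1}$, where $t_j=(j-\frac12)R/\eta$.

We decompose $u=W+B+\e$ with
$$W=\sum_{j=1}^nW_j,\qquad W_j=e^{i\gamma_j(t)}V(y-y_j(t)),$$
starting from $\gamma_j=\theta_j$, $y_j=jR$, $\alpha=\lambda$, $p=i\ka_0$. We impose \eqref{ortho}, and we require that
\begin{equation}\label{orthoW}
(u-W,iW_j)\ \text{ and }\ (u-W,\pa_yW_j)\ \text{ keep their initial values, which are }O^*(R^{-100}).
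\end{equation}
We call $\tau\le t_{n+1}$ a {\it good time} if this decomposition exists and is admissible on $[0,\tau]$, with
\begin{equation}\label{position}
|y_j(t)-jR+\eta t|\le\frac R{20},\qquad1\le j\le n,\quad t\in[0,\tau].
\end{equation}

Up to a good time, the Gram matrix of the $2n$ functions $iW_j,\pa_yW_j$ has an inverse of size $O^*(1)$. Indeed, $iQ^+$ and $(Q^+)'$ are independent, and the off-diagonal blocks are $O^*(R^{-2})$. The Jacobian of \eqref{orthoW} in $(\gamma_j,y_j)$ equals this matrix, up to signs and an error $O^*(R^{-\frac12})$, and \eqref{orthoW} does not involve $(\alpha,p)$. In view of the remark after Lemma \ref{mod}, all the parameters solve a regular system of ordinary differential equations. They can be continued beyond every good time, and they depend continuously on $\theta$.

\subsection{Energy estimate}

Let $\omega=\sum_j\la y-y_j\ra^{-2}$. From \eqref{V} and \eqref{position},
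\begin{equation}\label{inter}
|W|+|\pa_yW|\preceq\omega,\qquad\Big||W|^2W-\sum_j|W_j|^2W_j\Big|\preceq R^{-2}\omega .
\end{equation}

\begin{proposition}[Stability of the train]\label{energy}
If $\tau$ is a good time, then on $[0,\tau]$,
$$\|\e\|_{\Hh}+\big||\alpha|-\lambda\big|+\Mod+\sum_j\big(|\dot\gamma_j-1|+|\dot y_j+\eta|\big)\preceq R^{-1},\qquad|\Psi|\preceq R^{-1}\omega .$$
\end{proposition}

In particular $|\dot z|\preceq\ka$ and $|y_j-jR+\eta t|\preceq1$. So all the bounds in \eqref{boot} and \eqref{position} hold strictly, except possibly those on $\ka$.

\begin{proof}
Fix $\phi\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ on $[-\frac14,\frac14]$, and set
$$\phi_j=\phi\Big(\frac{y+\eta t}R-j\Big),\qquad M_j=\int\phi_j|u|^2,\qquad J_j=(\phi_j|D|u^-,u^-)-\frac14\int\phi_j|u|^4 .$$

\noindent{\bf Step 1:} Localized conservation laws. We claim that
\begin{equation}\label{flux}
|\dot M_j|+|\dot J_j|\preceq R^{-2}.
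\end{equation}
Let $Y=2|D|u^-$ and $Z=|u|^2u$, so that $\pa_tu=-iY+iZ$. Integrating by parts, we find
\begin{align*}
\dot M_j&=4(\phi_j\pa_yu^-,u^+)-2\int\phi_j'|u^-|^2+\eta\int\phi_j'|u|^2,\\
\dot J_j&=-(\phi_jY,iZ^+)+(\phi_j'u^-,Z^--Y)+\frac\eta2(\phi_j'Y,u^-)-\frac\eta4(\phi_j'u,Z).
\end{align*}
Each of the functions $f=u,Z,W,\pa_yW$ can be split as $f_1+f_2$, where $f_1$ is supported within distance $R/10$ of the lattice $R\mathbb Z-\eta t$, and
$$\|f_1\|_{L^1}\preceq1,\qquad\|f_2\|_{L^2}\preceq R^{-\frac12}.$$
This follows from \eqref{boot}, \eqref{position} and \eqref{inter}.

For $\xi>0>\xi'$ we have $|\xi'\hat\phi_j(\xi-\xi')|\lesssim\la R\xi\ra^{-2}\la R\xi'\ra^{-2}$. Moreover,
$$\int\la R\xi\ra^{-2}|\hat f(\xi)|\,d\xi\lesssim R^{-1}\|f_1\|_{L^1}+R^{-\frac12}\|f_2\|_{L^2}\preceq R^{-1}.$$
By Plancherel's formula, the first terms of $\dot M_j$ and $\dot J_j$ are $O^*(R^{-2})$.

The other terms contain $\phi_j'=O(R^{-1})$. Let $\Omega$ be the set of points at distance at least $R/5$ from the lattice. Off the diagonal, the kernels of $\Pi^\pm$ are $O(|y-y'|^{-1})$. Hence
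$$\|f^\pm\|_{L^2(\Omega)}\lesssim R^{-\frac12}\|f_1\|_{L^1}+\|f_2\|_{L^2}\preceq R^{-\frac12}.$$
This bounds the terms without $Y$. Those with $Y$ are $O(R^{-1}\|\chi u^-\|^2_{\Hh})$, where $\chi$ is a cut-off at scale $R$, supported in $\Omega$ and equal to $1$ near the support of $\phi_j'$. Now $u^-=W^-+\e^-$, and the last display gives $\|\chi W^-\|_{H^1}\preceq R^{-\frac12}$. This proves \eqref{flux}.

\smallskip\noindent{\bf Step 2:} The finite dimensional directions. We expand $M_j$ and $J_j$ using $u=W+v+U$, $\|v\|_{\Hh}^2\lesssim R^{-1}$ and $\|U\|_{L^2}\preceq R^{-10}$. We have $\|\phi_jW-W_j\|_{H^1}\preceq R^{-1}$, and $[|D|\Pi^-,\phi_j]=O(R^{-1})$ on $L^2$. So both $\phi_j|D|W^-$ and $|D|\Pi^-(\phi_jW^-)$ equal $|D|W_j^-+O^*(R^{-1})$ in $L^2$. With \eqref{V}, this gives
$$M_j=M(V)+2(W_j,v)+O^*(R^{-1}),\qquad J_j=J(V)-(W_j+\eta DW_j,v)+O^*(R^{-1}).$$
By \eqref{flux}, $M_j$ and $J_j$ vary by $O^*(R^{-1})$ on $[0,\tau]$, and $v(0)=O^*(R^{-10})$. Thus $(v,W_j)$ and $(v,DW_j)$ are $O^*(R^{-1})$. Together with \eqref{orthoW},
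\begin{equation}\label{dirs}
|\la v,W_j\ra|+|\la v,\pa_yW_j\ra|\preceq R^{-1}.
\end{equation}

\smallskip\noindent{\bf Step 3:} Coercivity. By \eqref{V}, all the $W_j$ are critical points of the same action $S=J+\frac12(\eta P+M)$. From \eqref{V} and \eqref{inter}, $S(W)=nS(V)+O^*(R^{-2})$ and $\|S'(W)\|_{L^2}\preceq R^{-2}$ at all times. So \eqref{cons} gives
\begin{equation}\label{action}
(S''(W)v,v)+\eta X=O^*\big(R^{-2}+\|v\|^3_{\Hh}\big).
\end{equation}
Take a smooth partition $\sum_{j=1}^n\chi_j^2=1$, with $\chi_j=1$ for $|y+\eta t-jR|\le R/4$ and $|\chi_j'|\lesssim R^{-1}$. On the support of $\chi_j$ we have $W=W_j+O^*(R^{-2})$. By the commutator bound in \eqref{standard}, up to errors $O^*(R^{-1})\|v\|^2_{L^2}$,
$$(S''(W)v,v)=\sum_j(S''(W_j)\chi_jv,\chi_jv),\qquad\|v\|^2_{\Hh}=\sum_j\|\chi_jv\|^2_{\Hh}.$$
The bound \eqref{dirs} also holds for $\chi_jv$ in place of $v$. We apply Lemma \ref{coer} to each term, after rescaling by $\eta$, and get
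$$(S''(W)v,v)\ge c\eta\|v\|^2_{\Hh}-O^*(R^{-2}).$$
The cubic term in \eqref{action} can be absorbed, so $\|v\|^2_{\Hh}+X\preceq R^{-2}$. The bounds on $\e$ and $|\alpha|$ follow from \eqref{control}.

\smallskip\noindent{\bf Step 4:} The parameters. By \eqref{V},
$$\Psi=i\Big(|W|^2W-\sum_j|W_j|^2W_j\Big)-\sum_j\big((\dot\gamma_j-1)iW_j-(\dot y_j+\eta)\pa_yW_j\big).$$
Let $m=\sum_j(|\dot\gamma_j-1|+|\dot y_j+\eta|)$. We differentiate \eqref{orthoW}, using $\pa_t(u-W)=2\pa_y\e^-+G$. By Step 3, both $u-W$ and $|u|^2u-|W|^2W$ are $O^*(R^{-1})$ in $L^2$. Hence $(\Psi,iW_j)$ and $(\Psi,\pa_yW_j)$ are $O^*(R^{-1}(1+m))$. Inverting the Gram matrix and using \eqref{inter}, we get $m\preceq R^{-1}$, and then $|\Psi|\preceq R^{-1}\omega$. The bound on $\Mod$ follows from \eqref{rough}.
\end{proof}

\subsection{Between the collisions}

Let $\tau$ be a good time. Since $\dot y_j\le-\eta/2$, there is at most one time $r_j$ with $y_j(r_j)=\eta\sqrt R$, and it depends continuously on $\theta$. The $j$-th collision interval is $I_j=[r_j,r_j+2\sqrt R]$. It is contained in $(t_j,t_{j+1})$. Let $\mathcal I$ be the complement of these intervals in $[0,\tau]$. On $\mathcal I$,
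$$|y_j|\ge4\Delta\quad\text{for all }j,\qquad\Delta:=\eta\sqrt R/8 .$$
The length of $\mathcal I$ can be much larger than $R$, so the bound $\Mod\preceq R^{-1}$ is not sufficient there. We use \eqref{fine} instead.

\begin{lemma}\label{gap}
There holds $\int_{\mathcal I}|\dot\ka/\ka|\,dt\preceq R^{-\frac18}$.
\end{lemma}

\begin{proof}
We have $|\dot\ka/\ka|\lesssim|w|+\Mod$, and $\int_{\mathcal I}|w|\preceq\sum_j\int_{\mathcal I}\la y_j\ra^{-2}\preceq R^{-\frac12}$. On $\mathcal I$, splitting the integrals at $|y|=\Delta$ gives
$$[\Psi]_p+[W\e]_p\preceq R^{-1}\Delta^{-1}\preceq R^{-\frac32}.$$
In view of \eqref{fine}, it remains to estimate $\int_{\mathcal I}\mathcal P_p\e^-$.

By \eqref{eqe} and Proposition \ref{energy},
$$(\pa_t-2\pa_y)\e^-=G^-,\qquad|G|\preceq(R^{-1}+|\e|)\omega+|B|+|\e|^3 .$$
So on $\mathcal I$, $G$ is the sum of a function which is supported in $|y|\ge3\Delta$ and is $O^*(R^{-1})$ in $L^1$, and of a function which is $O^*(R^{-\frac32})$ in $L^2$. Let $\chi$ be a cut-off equal to $1$ for $|y|\le\Delta$ and supported in $|y|\le2\Delta$, with $|\chi'|\lesssim\Delta^{-1}$. The kernel bound for $\Pi^-$ gives $\|\chi G^-\|_{L^2}\preceq\Delta^{-\frac12}R^{-1}$. Hence $f=\chi\e^-$ satisfies
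$$\|f\|_{L^2}\preceq R^{-1},\qquad\|(\pa_t-2\pa_y)f\|_{L^2}\preceq R^{-\frac54},\qquad\mathcal P_p(\e^--f)\lesssim\ka .$$

Let $g^*$ denote the Hardy--Littlewood maximal function of $g$, so that $\mathcal P_pg\lesssim g^*(z)$. Since $|\dot z|\le1$, for every interval $I\subset[0,\tau]$ and every $g\in L^2$,
$$\int_I\mathcal P_{p(t)}\big(g(\cdot+2t)\big)\,dt\lesssim\int_Ig^*(z(t)+2t)\,dt\lesssim|I|^{\frac12}\|g\|_{L^2}.$$
If $I\subset\mathcal I$ and $|I|\le R^{\frac14}$, Duhamel's formula on $I$ therefore gives
$$\int_I\mathcal P_pf\,dt\preceq R^{\frac18}\big(R^{-1}+R^{\frac14}R^{-\frac54}\big)=2R^{-\frac78}.$$
The set $\mathcal I$ is a union of $O^*(R^{\frac34})$ such intervals.
\end{proof}

\subsection{The collisions}

Let $\Gamma_*=2\vartheta+(1-\lambda^2)\sqrt R$.

\begin{lemma}\label{collision}
For $t\in I_j\cap[0,\tau]$, $|\log(\ka(t)/\ka(r_j))|\lesssim\log n$. If $I_j\subset[0,\tau]$ and the phase shift satisfies
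\begin{equation}\label{phase}
\arg\alpha(r_j)-\gamma_j(r_j)=\Gamma_*,
\end{equation}
then $\ka(r_j+2\sqrt R)=e^{-2\nu+o(1)}\ka(r_j)$, uniformly in $j$ and $\theta$.
\end{lemma}

\begin{proof}
Write $t=r_j+\sqrt R+s$ with $|s|\le\sqrt R$, and let $\gamma=\gamma_j(r_j)+\sqrt R$. By Proposition \ref{energy}, $\gamma_j(t)=\gamma+s$ and $y_j(t)=-\eta s$, up to errors $O^*(R^{-\frac12})$. Hence
$$w(t)=e^{i(\gamma+s)}Q_\beta(s)+O^*\big(R^{-\frac12}\la s\ra^{-2}+R^{-2}\big).$$
Let $\zeta(s)=e^{-\frac i2(\gamma+\lambda^2s)}\psi(t)$, so that $|\zeta|^2=\ka$. By \eqref{psi} and Proposition \ref{energy}, $\zeta$ solves \eqref{ode} up to an error bounded by $e(s)|\zeta|$, with $\int e\preceq R^{-\frac12}$. The first claim follows from $\int|Q_\beta|\lesssim\log n$.

The propagators of \eqref{ode} are $O^*(1)$, and $\int_{|s|>\sqrt R}|Q_\beta|\preceq R^{-\frac12}$. So Duhamel's formula gives
$$\zeta(\sqrt R)=\Sigma_\lambda\zeta(-\sqrt R)+O^*(R^{-\frac12})|\zeta(-\sqrt R)| .$$
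Condition \eqref{phase} says that $\arg\zeta(-\sqrt R)=\vartheta$. We conclude by Proposition \ref{reflect}, since $e^\nu\preceq1$.
\end{proof}

\subsection{Choice of the phases}

The estimates above are too rough to predict the phases at the collision times. We do not need to predict them, because their drifts are bounded continuous functions of $\theta$.

\begin{proposition}\label{foc}
Let $T=n^3R$. There exists $\theta\in\R^n$ such that the decomposition is admissible on $[0,T]$ and, for an absolute constant $c_0>0$,
\begin{equation}\label{conc}
\ka(t)\preceq\ka_0\,e^{-c_0nt/T},\qquad0\le t\le T .
\end{equation}
\end{proposition}

\begin{proof}
We define closed sets $\mathcal S_1\supset\dots\supset\mathcal S_n$ such that $t_{j+1}$ is a good time for all $\theta\in\mathcal S_j$. By Lemmas \ref{gap} and \ref{collision}, up to a good time $\ka$ varies by a factor at most $n^C\ll R$ on $[0,t_2]$ and on each $[t_j,t_{j+1}]$. All the other bounds are improved by Proposition \ref{energy}. By a continuity argument, we may take
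$$\mathcal S_1=\R^n,\qquad\mathcal S_{j+1}=\{\theta\in\mathcal S_j:\ Re^{-n^2}\le\ka(t_{j+1})\le R^{-201}\}.$$
For $\theta\in\mathcal S_j$ and with $\arg\alpha(0)=0$, let
$$F_j(\theta)=\arg\alpha(r_j)-\big(\gamma_j(r_j)-\theta_j\big)-\Gamma_* .$$
This function is continuous. It is bounded, since $|\dot\alpha|+|\dot\gamma_j|\preceq1$ and $r_j\le t_{n+1}$. By Tietze's theorem it extends to a bounded continuous function on $\R^n$. By Brouwer's theorem, the extended map $(F_1,\dots,F_n)$ has a fixed point $\theta$.

For this $\theta$, Lemma \ref{gap} gives $\ka(t_1)=(1+o(1))\ka_0$. Suppose that $\theta\in\mathcal S_j$. For each $k\le j$ the equation $\theta_k=F_k(\theta)$ is \eqref{phase}, so Lemmas \ref{gap} and \ref{collision} give
$$e^{-3\nu}\ka(t_k)\le\ka(t_{k+1})\le e^{-\nu}\ka(t_k).$$
Since $n\nu\lesssim n\log n\ll n^2$, it follows that $\theta\in\mathcal S_{j+1}$ if $j<n$. By induction $\theta\in\mathcal S_n$, and $t_{n+1}\ge T$ is a good time. On $[t_j,t_{j+1}]$ we have $\ka\preceq\ka_0e^{-\nu_0j}$ and $nt/T\le j+\frac12$. This proves \eqref{conc}.
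\end{proof}

\section{The defocusing case}\label{secD}

For $\sigma=-1$ the bubble rotates in the same direction as the linear waves of \eqref{eq}, so one of these waves can drive it.

\begin{proposition}\label{defoc}
Let $\sigma=-1$, $T=n^3$ and $\ka_0=R^{-202}$. There is a solution with an admissible decomposition on $[0,T]$ such that $p(0)=i\ka_0$, $\|W(0)\|_{H^m}\le C_mn^{-\frac12}$ for all $m$, and \eqref{conc} holds.
\end{proposition}

\begin{proof}
{\bf Step 1:} The background. Fix a real Schwartz function $\chi$ with compactly supported Fourier transform, such that $1\le\chi\le2$ on $[0,2]$. Let $b=n^{-2}$, and let $W$ be the exact solution of \eqref{eq} with
$$W(0,y)=b\,\chi(y/T)e^{-iy/2}\in L^2_- .$$
Thus $\Psi=0$. Since $b^2T=n^{-1}$, a contraction argument in the Wiener algebra gives $W(t,y)=W(0,y+2t)+O(b^3T)$, uniformly for $0\le t\le T$. Therefore
$$\|W\|_{L^\infty}\lesssim b,\qquad w(t)=b\,\chi(2t/T)e^{-it}+O(b/n),$$
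and Gronwall's lemma gives $\|W\|_{H^1}\lesssim1$.

\smallskip\noindent{\bf Step 2:} The remainder. Let $u(0)=W(0)+e^{2i\vartheta_0}q_{i\ka_0}$, with $\vartheta_0\in[\frac\pi3,\frac{2\pi}3]$. Suppose that the decomposition is admissible on $[0,\tau]\subset[0,T]$, and let $\rho_*=\sup_{[0,\tau]}\|\e\|_{\Hh}$. We have
$$\frac d{dt}\|u-W\|_{L^2}\lesssim b^2\|u-W\|_{L^2}+\|B+\e\|^3_{L^6}.$$
With \eqref{Uv}, this gives $\|v\|_{L^2}\preceq\rho_*^3+R^{-10}$. Since $E=J+\frac12P$ and $E(W)$ is constant, \eqref{cons} yields
$$\|v\|^2_{\dHh}+X\preceq\|v\|_{L^2}+R^{-2}.$$
By \eqref{control}, $\rho_*^2\preceq\rho_*^3+R^{-2}$, and so $\rho_*\preceq R^{-1}$. Then \eqref{control} and \eqref{rough} give $||\alpha|-1|+\Mod\preceq R^{-1}$ and $|\dot z|\preceq\ka$. Again, only the bounds on $\ka$ in \eqref{boot} can fail.

\smallskip\noindent{\bf Step 3:} Shooting. Write $e^{it/2}\psi=\sqrt\ka\,e^{i\vartheta(t)}$, with $\vartheta(0)=\vartheta_0$. By \eqref{psi},
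$$\dot\vartheta=-b\,\chi(2t/T)\sin2\vartheta+o(b),\qquad\frac{\dot\ka}\ka=2b\,\chi(2t/T)\cos2\vartheta+o(b).$$
As long as $\vartheta\in[\frac\pi3,\frac{2\pi}3]$, we have $-5b\le\dot\ka/\ka\le-b/2$. Since $bT=n$, the bounds on $\ka$ then hold strictly. At both endpoints of this interval, $\dot\vartheta$ points strictly outwards. So the values of $\vartheta_0$ for which $\vartheta$ exits before time $T$ through the left endpoint, and those for which it exits through the right one, form two disjoint nonempty relatively open sets. By connectedness, some $\vartheta_0$ belongs to neither. For this value, \eqref{conc} holds with $c_0=\frac12$.
\end{proof}

\section{Proof of the theorems}\label{secP}

\subsection{Proof of Theorem \ref{packet}}

Let $u$ be given by Proposition \ref{foc} or Proposition \ref{defoc}. In both cases $\|W(0)\|_{L^2}\lesssim n^{-\frac12}$, and $\|W(0)\|_{\dot H^m}\le C_mn^{2m}$ for $m\ge1$. Also $\|B(0)\|_{\dot H^m}\le C_m\ka_0^{\frac12-m}$ for $m\ge0$. Hence the solution of \eqref{hw} defined by
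$$u_n(t,x)=\ka_0^{\frac12}\,u\big(\ka_0t,\ka_0(x-t)\big)$$
satisfies $\|u_n(0)\|_{H^m}\le C_mn^{-\frac12}$ for all $m$.

Define $A$ by $n^A=T/\ka_0$. It does not depend on $n$. We have $\|\Pi_{>1/\ka}B\|_{\dHh}\gtrsim1$, while $\|\Pi_{>1/\ka}(W+\e)\|_{\dHh}=o(1)$ by \eqref{boot}. So, for $0\le t\le n^A$,
$$\|\Pi_{>N(t)}u_n(t)\|_{\dHh}\gtrsim\ka_0^{\frac12}\gg n^{-A},\qquad N(t):=\frac{\ka_0}{\ka(\ka_0t)}.$$
If $t\ge(n/2)^A$, then \eqref{conc} gives $N(t)\ge n^{-C}\exp(2^{-A}c_0n)\ge e^{cn}$, with $c=2^{-A-1}c_0$. \qed

\subsection{Proof of Theorem \ref{main}}

Let $\Phi_t$ be the flow of \eqref{hw}.

\smallskip\noindent{\bf Step 1:} Decoupling. We recall the argument of \cite[Section 2]{Ch1}. Let $f,g\in H^1$, with $\|f\|_{L^2}+\|g\|_{L^2}<\|Q\|_{L^2}$ if $\sigma=1$. On a compact time interval the two orbits are compact in $H^1$. By density of $C_c^\infty$, the mixed terms of the nonlinearity at $\Phi_tf+(\Phi_tg)(\cdot-x_0)$ tend to zero in $H^1$ as $x_0\to\infty$, uniformly in time. Since $H^1$ is an algebra, Gronwall's lemma gives
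$$\Phi_t\big(f+g(\cdot-x_0)\big)-\Phi_tf-(\Phi_tg)(\cdot-x_0)\to0\quad\text{in }H^1,$$
locally uniformly in $t$. By the Riemann--Lebesgue lemma, for every $N$ and locally uniformly in $t$,
\begin{equation}\label{decouple}
\big\|\Pi_{>N}\Phi_t\big(f+g(\cdot-x_0)\big)\big\|^2_{\dHh}\to\|\Pi_{>N}\Phi_tf\|^2_{\dHh}+\|\Pi_{>N}\Phi_tg\|^2_{\dHh}.
\end{equation}

\smallskip\noindent{\bf Step 2:} Gluing. Let $f\in\mathcal X^\infty$, and let $k_0$ be large. We define
$$f_k=f+\sum_{l=k_0}^ku_{2^l}(0,\cdot-x_l).$$
By Theorem \ref{packet} and \eqref{decouple}, we can choose the $x_k$ inductively so that, for all $n=2^l$ with $k_0\le l\le k$,
$$\|\Pi_{>e^{cn}}\Phi_tf_k\|_{\dHh}>\tfrac12n^{-A}\qquad\text{for }(n/2)^A\le t\le n^A .$$
Indeed, at each stage there are finitely many strict inequalities on compact time intervals. The sequence $f_k$ converges in $H^\infty$ to a limit $u_0$, with $\|u_0-f\|_{H^m}\le4C_m2^{-k_0/2}$. For $k_0$ large, the mass condition of Step 1 holds at every stage, and $u_0$ lies in any prescribed neighbourhood of $f$ in $\mathcal X^\infty$.

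The lower bounds pass to the limit, and the time intervals cover a neighbourhood of $+\infty$. On each of them, $t^{1/A}\le n\le2t^{1/A}$. So for all large $t$ and all $s>\frac12$,
$$\|\Phi_tu_0\|_{H^s}\ge\frac1{2^{A+1}t}\exp\Big(c\big(s-\tfrac12\big)t^{\frac1A}\Big).$$
This proves \eqref{growth} for any $a>0$ which is smaller than $1/A$ for both signs.

\smallskip\noindent{\bf Step 3:} Genericity. For every integer $m\ge1$ with $\frac12+\frac1m\le r$, the set
$$\mathcal O_m=\big\{u_0\in\mathcal X^r:\ \|\Phi_tu_0\|_{H^{\frac12+\frac1m}}>m\,e^{t^a}\ \text{ for some }t\ge m\big\}$$
is open in $\mathcal X^r$. It is dense by Step 2, because $\mathcal X^\infty$ is dense in $\mathcal X^r$. By Baire's theorem, $\bigcap_m\mathcal O_m$ is a dense $G_\delta$ set, and its elements have the required property. \qed

\end{document}
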